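# The phase transition of a branching annihilating random walk: exact solution and convergence to annihilating Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let particles on $\mathbb Z$ hop to the right at rate $\alpha$, place two offspring on the next two sites at rate $1-\alpha$, and annihilate in pairs when they meet. We prove that the system started from two neighbours survives with probability $\max\{0,\frac{1-2\alpha}{1-\alpha}\}$. Started from one particle, it consists of one particle for a fraction $\max\{0,2-\frac1\alpha\}$ of the time. Both formulas were conjectured by Swart and Vrbenský. They give the critical point $\frac12$ and the order parameter exponent $1$ of a parity-conserving phase transition, and they hold for a two-parameter family of systems. The reason is that the generator is a multiple of the square of an operator which changes parity. From this we also obtain the spreading exponent $0$ and a length scale diverging with exponent $2$. Finally, we show that the whole subcritical phase rescales to annihilating Brownian motions, and we identify the entrance law for arbitrary initial conditions.

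## 1 Introduction

Let each particle of a configuration on $\mathbb Z$ hop one step to the right at rate $\alpha$, and place offspring on the two sites to its right at rate $1-\alpha$. Two particles on the same site annihilate, so the parity of the number of particles is conserved. The particles are the interfaces of a nonlinear voter model, the *one-sided rebellious voter model* of Swart and Vrbenský [SV10].

For $\alpha=1$ this is a discrete version of annihilating Brownian motions (aBMs). Hammer, Ortgiese and Völlering [HOV] used the continuous-space voter model to classify the entrance laws of aBMs, that is, the ways in which a very dense system of interfaces thins out; see also [TZ11, TZ26]. Once interfaces can branch, they need not thin out at all. One would like to know how much branching the picture of [HOV] tolerates, and how it breaks down.

The breakdown is the *parity-conserving* phase transition, the main example of a transition into an absorbing state that differs from directed percolation. It was found in [GKT84] and has been studied by field theory [CT98] and by extensive simulation [Je94, Pa13]. In population biology it is the transition to coexistence under balancing selection [NP99, SS08].

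Rigorous work is hampered by the lack of monotonicity. The solvable model of Sudbury [Su90] has no nontrivial transition. For the two-sided rebellious voter model, Sturm and Swart [SS08] proved coexistence for $\alpha$ near $0$. Swart [Sw13] showed, for a class containing both rebellious models, that a strong form of interface tightness would imply clustering. For the one-sided model, Swart and Vrbenský [SV10] found that their simulations fit two simple formulas with critical point $\frac12$, and they left these unexplained.

In this paper we prove these formulas (Theorem 2.1), also for a family of deformations of the model. We know of no earlier determination of a nontrivial parity-conserving critical point or of its exponents. We then find the homogeneous invariant laws (Theorem 2.2) and two further exponents (Theorem 2.3). Theorem 2.5 answers the question above: the entrance laws of [HOV] describe the large-scale behaviour for every $\alpha>\frac12$.

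The results are stated in Section 2. Section 3 introduces the main tool, a square root of the generator, and Section 4 contains the proofs. The appendix covers the construction of the process and two technical lemmas.

### 1.1 Notation and preliminaries

Throughout, $\alpha\in(0,1)$ and $\lambda:=1-\alpha$. The letters $A,B$ denote finite subsets of $\mathbb Z$, called even or odd according to their cardinality. We write $A(j)$ for the indicator of $j\in A$ and $\triangle$ for the symmetric difference. We put $\operatorname{diam}A=\max A-\min A$ and $\operatorname{diam}\emptyset=0$.

Let $\theta$ satisfy
$$\theta\ge-1,\qquad \alpha+\lambda\theta>0,\qquad \lambda\theta^2\le\alpha. \tag{1.1}$$
We consider the Markov chain $(X_t)_{t\ge0}$ with generator
$$Lf(A)=\sum_j r_j(A)\,\big[f(A\triangle\{j,j+1\})-f(A)\big].$$
With $a=A(j-1)$ and $d=A(j+2)$, the rates are as follows.

| change at $(j,j+1)$ | rate $r_j(A)$ |
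|---|---|
| $00\to11$ | $\lambda a$ |
| $10\to01$ | $\alpha+\lambda\theta+\lambda(1+\theta)a$ |
| $01\to10$ | $\lambda(1+\theta)a$ |
| $11\to00$ | $\alpha+\lambda(1+\theta)^2a-\lambda\theta^2d$ |

For $\theta=0$ we get $r_j(A)=\alpha A(j)+\lambda A(j-1)$, which is the system described above. We write $(P_t)$ for the semigroup and put
$$\rho_t:=\mathbb P_{\{0,1\}}(X_t\ne\emptyset),\qquad \chi_t:=\mathbb P_{\{0\}}(|X_t|=1).$$

The *shape* of $X_t$, meaning $X_t$ modulo translations, is a Markov chain on a countable set, and $\chi_t$ is one of its return probabilities. Hence $\chi:=\lim\chi_t$ exists, as does $\rho:=\lim\rho_t$. The case $\chi>0$ is called *interface tightness* [CD95]. In that case the shape started from $\{0\}$ converges in total variation to an invariant law $\pi$. Since $\pi$ gives mass $\chi$ to the singleton,
$$\mathbb E_{\{0\}}[f(X_t)]\le\chi^{-1}\pi(f)\qquad\text{for translation invariant }f\ge0. \tag{1.2}$$

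For $\theta=0$, the voter model $(\eta_t)$ on $\{0,1\}^{\mathbb Z}$ is built from independent Poisson clocks. At rate $\alpha$, the value $\eta(j)$ is replaced by $\eta(j-1)$; we call this an $\alpha$-ring at $j$. At rate $\lambda$, it is replaced by $\eta(j)+\eta(j-1)+\eta(j-2)$ mod $2$. The interface set
$$I(\eta_t):=\{j:\eta_t(j-1)\ne\eta_t(j)\}$$
then jumps with the rates $r_j$.

Let $\eta_A(i):=|A\cap(-\infty,i]|$ mod $2$, so that $I(\eta_A)=A$. Starting from the configurations $\eta_A$ couples the chains $X^A$ for all $A$, and
$$X_t^{A\triangle A'}=X_t^A\triangle X_t^{A'}. \tag{1.3}$$

Write $\langle\eta,B\rangle\in\{0,1\}$ for the parity of $\sum_{i\in B}\eta(i)$, regarded as a real number. Read the clocks backwards from time $t$. At a ring at $j\in B$, replace $B$ by $B\triangle\{j-1,j\}$ or $B\triangle\{j-2,j-1\}$, according to the type of the ring. This defines sets $Y_t^B$ satisfying the duality of [SV10]:
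$$\langle\eta_t,B\rangle=\langle\eta_0,Y_t^B\rangle\ \text{ for all }B,\qquad (Y_t^B)_B\overset d=(-X_t^{-B})_B. \tag{1.4}$$

For even $A$ let $m(A):=\sum_i\eta_A(i)$, and put $m=0$ on odd sets. An even set $A$ is the symmetric difference of $m(A)$ pairs of neighbours. So (1.3) and (1.4) give, for even $A$ and arbitrary $\eta_0$,
$$\mathbb P_A(X_t\ne\emptyset)\le m(A)\rho_t,\qquad \mathbb P(j\in I(\eta_t))\le\rho_t. \tag{1.5}$$

Constants $c,C\in(0,\infty)$ may depend on the parameters and on a test function.

## 2 Results

### 2.1 The phase transition

Our main result is the following.

**Theorem 2.1.** *Assume (1.1). Then*
$$\alpha\chi_t-(1-\alpha)\rho_t=2\alpha-1\qquad\text{for all }t\ge0, \tag{2.1}$$
*and*
$$\rho=\max\Big\{0,\frac{1-2\alpha}{1-\alpha}\Big\},\qquad \chi=\max\Big\{0,2-\frac1\alpha\Big\}. \tag{2.2}$$

For $\theta=0$, (2.2) is the conjecture of [SV10]. For each $\theta\in(-1,1)$, condition (1.1) holds in a neighbourhood of $\alpha=\frac12$, so we obtain a line of critical points.

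**In the remaining theorems, $\theta=0$.** We first turn to infinite systems.

**Theorem 2.2.**

*a) If $\alpha\ge\frac12$, then $\mathbb P(j\in I(\eta_t))\to0$ uniformly in $j$ and $\eta_0$. In particular, all invariant laws are concentrated on the two constant configurations.*

*b) If $\alpha<\frac12$, there is exactly one invariant law that is translation invariant and gives no mass to the constant configurations. It is the limit law of $\eta_t$ started from fair coin flips, and its density of interfaces is $\frac{1-2\alpha}{2(1-\alpha)}$.*

### 2.2 Critical exponents

For odd $A$, let $\ell(A):=\min_j m(A\triangle\{j\})$. This is the number of sites at which $\eta_A$ has to be changed to become a single step.

**Theorem 2.3.**

*a) If $\alpha=\frac12$, then for all $t>0$,*
$$1\le\frac1t\int_0^t\mathbb E_{\{0,1\}}|X_s|\,ds\le4.$$

*b) If $\alpha>\frac12$, then $\bar n:=\pi(|A|)$ is finite and $v:=(2\alpha-1)\bar n$ lies in $[\alpha,3-2\alpha]$. Put*
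$$\xi:=\frac{(1-\alpha)\,v}{(2\alpha-1)^2}.$$
*Then for all integers $R\ge1$,*
$$\pi(\ell\ge R)\le\frac\xi R,\qquad \frac{\pi\big(|A|\,\mathbf 1_{\{\operatorname{diam}A<R\}}\big)}{\pi(|A|)}\le\frac R\xi.$$
*Moreover, $\liminf_{R\to\infty}R\,\pi(\operatorname{diam}A>R)\ge\xi$.*

**Remark 2.4.** By Theorems 2.1 and 2.2, the order parameter exponent is $\beta=1$. The values $1$, $13/14$ and about $0.92$ have all been proposed for the parity-conserving class; see the account in [SV10].

Theorem 2.3a) says that the spreading exponent, defined by the growth of $\mathbb E_{\{0,1\}}|X_t|$, is $0$ in the time-averaged sense. This value was conjectured in [Je94] and measured as $0.0000(2)$ in [Pa13].

By part b), the equilibrium interface typically has at most of order $\xi$ misplaced sites, while a typical particle sees a diameter at least of order $\xi$. Reading $\xi$ as the correlation length gives $\nu_\perp=2$, in agreement with the conjecture $\beta/\nu_\perp=\frac12$ of [Je94].

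We do not determine the dynamical exponent, and we do not prove that other parity-conserving systems share these values.

### 2.3 Convergence to annihilating Brownian motions

Let $\mathcal M_1$ be the compact metrizable space of densities $u:\mathbb R\to[0,1]$ with the vague topology, and write $u(\phi)=\int u\phi$. Let $\mathcal D$ be the space of locally finite subsets of $\mathbb R$. As in [HOV], we identify such a set with the pair $[u]=\{u,1-u\}$ of $\{0,1\}$-valued functions that jump exactly at its points, and we give $\mathcal D$ the quotient topology. We use two known facts.

**(F1)** ([Ev97, DEFKZ00]; see [HOV, Thm. 3.1].) The *continuous-space voter model* $(u_t)$ is a Feller process on $\mathcal M_1$ with continuous paths. Its semigroup $(Q_t)$ is determined by
$$\mathbb E_u\prod_{i=1}^k u_t(x_i)=\mathbb E\prod_{y\in\{W_1(t),\dots,W_k(t)\}}u(y)\qquad\text{for a.e. }(x_1,\dots,x_k),$$
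where $W_1,\dots,W_k$ are coalescing Brownian motions started from $x_1,\dots,x_k$.

**(F2)** ([HOV18]; [HOV, Thms. 2.1 and 3.2].) Almost surely, for all $t>0$, the density $u_t$ is $\{0,1\}$-valued with a locally finite set of jumps. The jumps form a system of aBMs whose entrance law depends only on $[u_0]$. Different classes give different entrance laws, and every entrance law is a mixture of these.

Let $\alpha>\frac12$, and represent shapes by sets with $\min A=0$. We define the *effective density* of a configuration $\eta$ by
$$\bar\eta(i):=\sum_A\pi(A)\,\langle\eta,i-A\rangle\in[0,1].$$

**Theorem 2.5.** *Let $\alpha>\frac12$. Then $ct^{-1/2}\le\rho_t\le Ct^{-1/2}$ for $t\ge1$, and there is $\sigma\in(0,\infty)$ with the following property. For arbitrary initial configurations $\eta_0^N$, put $t_N:=N^2t/\sigma^2$ and*
$$u_t^N(x):=\eta^N_{t_N}(\lfloor Nx+vt_N\rfloor),\qquad \bar u_t^N(x):=\bar\eta^N_{t_N}(\lfloor Nx+vt_N\rfloor),\qquad \mathbf X_t^N:=\frac{I(\eta^N_{t_N})-vt_N}N.$$

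*a) If $\bar u_0^N\to u$ in $\mathcal M_1$, then $(u_t^N)_{t>0}$ converges in distribution, locally uniformly in $t>0$, to the continuous-space voter model started from $u$.*

*b) The $\mathcal D$-valued processes $(\mathbf X_t^N)_{t>0}$ converge in the same sense if and only if the classes $[\bar u_0^N]$ converge to some $[u]$. The limit is then the system of aBMs with the entrance law given by $[u]$.*

**Example 2.6.**

- If every site initially holds a particle, then $\bar\eta_0(i)+\bar\eta_0(i+1)=1$. We obtain $[\frac12]$, the entrance law of [TZ11].
- If the $\eta_0(i)$ are independent with mean $q$, the ergodic theorem gives the constant $u=\frac12\big(1-\pi((1-2q)^{|A|})\big)$. For $0<q<\frac12$ this exceeds $q$. Thus the entrance law is not determined by the vague limit of $u_0^N$, as it is without branching.

## 3 A square root of the generator

In this section $\theta$ is any value satisfying (1.1). Define
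$$\kappa_j(A):=(-1)^{|A\cap(-\infty,j)|},\qquad w(a,b,c):=\lambda a+b\big(\alpha+\lambda\theta(a+c)\big),$$
and let $w_j(A):=w(A(j-1),A(j),A(j+1))$. For any function $f$ on finite sets, put
$$Sf(A):=\sum_j\kappa_j(A)\,w_j(A)\,f(A\triangle\{j\}).$$
The sum is finite. For $\theta=0$ and $A=\{a_1<\dots<a_n\}$, it reads
$$Sf(A)=\sum_{k=1}^n(-1)^{k-1}\big[\alpha f(A\setminus\{a_k\})-\lambda f(A\triangle\{a_k+1\})\big]. \tag{3.1}$$

**Proposition 3.1.** *We have $S1=(\alpha-\lambda)\mathbf 1_{\rm odd}$ and $S^2=-\lambda L$.*

*Proof.* In $S1(A)$, a particle at $j$ contributes $\alpha\kappa_j+\lambda\kappa_{j+1}=(\alpha-\lambda)\kappa_j$. A pair of particles at $j,j+1$ contributes in addition $\lambda\theta(\kappa_j+\kappa_{j+1})=0$. The signs of successive particles alternate, which gives the first claim.

The function $S\mathbf 1_{\rm odd}$ vanishes on odd sets and equals $S1=0$ on even sets. Hence $S^21=0=L1$, and it suffices to compare the off-diagonal entries of $S^2$ and $-\lambda L$.

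For $i<j$ we have $\kappa_j(A\triangle\{i\})=-\kappa_j(A)$ and $\kappa_i(A\triangle\{j\})=\kappa_i(A)$. So the coefficient of $f(A\triangle\{i,j\})$ in $S^2f(A)$ is
$$\kappa_i(A)\kappa_j(A)\big[w_j(A)\,w_i(A\triangle\{j\})-w_i(A)\,w_j(A\triangle\{i\})\big].$$
This vanishes if $j\ge i+2$. If $j=i+1$ and $a,b,c,d$ are the values of $A$ at $i-1,\dots,i+2$, it equals
$$(1-2b)\big[w(b,c,d)\,w(a,b,1-c)-w(a,b,c)\,w(1-b,c,d)\big].$$
Now use
$$w(a,0,c)=\lambda a,\qquad w(1,1,d)-w(0,1,d)=\lambda(1+\theta),\qquad w(a,1,1)-w(a,1,0)=\lambda\theta.$$
For $bc=00,10,01,11$, the coefficient is $-\lambda$ times
$$\lambda a,\qquad w(a,1,1),\qquad \lambda(1+\theta)a,\qquad (1+\theta)w(a,1,0)-\theta w(0,1,d),$$
respectively. These are the four rates in the table. $\square$

Let $\mathcal P$ be the class of functions bounded by a polynomial in $\|A\|:=1+\max_{a\in A}|a|$, where $\|\emptyset\|=1$. Since $S$ commutes with $L$, it commutes with $P_t$ on $\mathcal P$; see Section A.1. Evaluating $P_tSf=SP_tf$ at $\{0\}$ gives the identity behind all our results:
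$$\mathbb E_{\{0\}}[Sf(X_t)]=\alpha f(\emptyset)-\lambda\,\mathbb E_{\{0,1\}}[f(X_t)],\qquad f\in\mathcal P. \tag{3.2}$$

**Remark 3.2.** In the language of physics, $\kappa_j$ is a Jordan–Wigner sign and $S$ is a supercharge. Quantum spin chains whose Hamiltonian is the square of such an operator are studied, for example, in [SK17, OF18, FP23]. To our knowledge, this structure has not been noticed for branching annihilating walks.

## 4 Proofs of results

*Proof of Theorem 2.1.* For $f=\mathbf 1_{\{A=\emptyset\}}$ we have $Sf=\alpha\mathbf 1_{\{|A|=1\}}$. So (3.2) gives $\alpha\chi_t=\alpha-\lambda(1-\rho_t)$, which is (2.1). In the limit,
$$\alpha\chi-\lambda\rho=\alpha-\lambda. \tag{4.1}$$

We claim that $\chi\rho=0$. Suppose $\chi>0$, and let $f_R$ be the indicator of the even sets of diameter at most $R$.

Let $A$ be odd. The weight $w_j(A)$ vanishes unless $\min A\le j\le\max A+1$, and all but at most three such $j$ satisfy $\operatorname{diam}(A\triangle\{j\})=\operatorname{diam}A$. By the formula for $S1$,
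$$|Sf_R(A)|\le|\alpha-\lambda|+3\max|w|,\qquad\text{and}\qquad Sf_R(A)=\alpha-\lambda\ \text{ if }R>\operatorname{diam}A.$$

The empty set can be reached from every even set. Indeed, by (1.1) the second particle from the right can hop until it is next to the rightmost one, and the two can then annihilate. So the finitely many nonempty even shapes of diameter at most $R$ are transient, and $\mathbb E_{\{0,1\}}[f_R(X_t)]\to1-\rho$.

Letting $t\to\infty$ in (3.2), we get
$$\pi(Sf_R)=\alpha-\lambda+\lambda\rho.$$
By bounded convergence, the left side tends to $\alpha-\lambda$ as $R\to\infty$. Hence $\rho=0$, which proves the claim.

The only nonnegative solution of (4.1) with $\chi\rho=0$ is (2.2). $\square$

From now on $\theta=0$.

*Proof of Theorem 2.2.* Part a) follows from (1.5) and $\rho=0$.

For b), start from fair coin flips. By (1.4),
$$\mathbb E(-1)^{\langle\eta_t,B\rangle}=\mathbb P(Y_t^B=\emptyset),$$
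which converges for every $B$. So the law of $\eta_t$ converges to a translation invariant law $\nu$, which is invariant by the Feller property. Taking $B=\{0,1\}$ shows that its density of interfaces is $\rho/2>0$. The constant configurations are traps, so conditioning $\nu$ on their complement gives a law of the required kind.

Let $\nu'$ be any law of that kind, and put $g(B):=\int(-1)^{\langle\eta,B\rangle}\nu'(d\eta)$. By invariance and duality,
$$g(B)=\frac1T\int_0^T\mathbb E\,g(Y_t^B)\,dt.$$
By Lemmas A.1 and A.2, the right side converges to $\lim_t\mathbb P(Y_t^B=\emptyset)$. Hence $\nu'=\nu$. $\square$

*Proof of Theorem 2.3.* For $A=\{a_1<\dots<a_n\}$, let $p(A):=\sum_k(-1)^{k-1}a_k$. Then $p=-m$ on even sets, and $\min A\le p(A)\le\max A$ on odd sets. We have
$$\sum_k(-1)^{k-1}p(A\setminus\{a_k\})=m(A), \tag{4.2}$$
because the coefficient of $(-1)^{l-1}a_l$ on the left is
$$\sum_{k>l}(-1)^{k-1}-\sum_{k<l}(-1)^{k-1}=-\mathbf 1_{\{n\text{ even}\}}.$$
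Also $p(A\triangle\{a_k+1\})=p(A\setminus\{a_k\})-(-1)^{k-1}$, whether or not $a_k+1\in A$. So (3.1) gives
$$Sp(A)=(\alpha-\lambda)m(A)+\lambda|A|.$$

Write $n_1(t):=\mathbb E_{\{0\}}|X_t|$ and $n_2(t):=\mathbb E_{\{0,1\}}|X_t|$. With $f=p$, identity (3.2) says that $n_1(t)=\mathbb E_{\{0,1\}}m(X_t)$. With $f=Sp$ and Proposition 3.1, it then says that
$$\mathbb E_{\{0\}}[Lp(X_t)]=(\alpha-\lambda)n_1(t)+\lambda n_2(t).$$

The minimum of an odd set increases by at least $1$ at rate $\alpha$ and never decreases. The maximum increases by $1$ at rate at most $1$, and by $2$ at rate $\lambda$. Therefore
$$\alpha t\le\mathbb E_{\{0\}}p(X_t)=\int_0^t\big[(2\alpha-1)n_1(s)+\lambda n_2(s)\big]\,ds\le(3-2\alpha)t. \tag{4.3}$$
For $\alpha=\frac12$ this is a).

Let $\alpha>\frac12$. By (4.3) and Fatou's lemma, $\bar n<\infty$. By (1.2), the variables $|X_t^{\{0\}}|$ are uniformly integrable, so $n_1(t)\to\bar n$. By (1.3) and $\rho_t\to0$, uniform integrability also gives $n_2(t)\to0$. Hence
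$$v=(2\alpha-1)\bar n=\lim_{t\to\infty}t^{-1}\mathbb E_{\{0\}}p(X_t)\in[\alpha,3-2\alpha]. \tag{4.4}$$

Next take $f=m\wedge R$. Since $|Sf(A)|\le R|A|$ and $\rho_t\to0$, letting $t\to\infty$ in (3.2) gives $\pi(Sf)=0$. To compute $Sf$, fix an odd $A$ and put
$$F(j):=m(A\triangle\{j\})=\sum_{i<j}\eta_A(i)+\sum_{i\ge j}(1-\eta_A(i)).$$
This function has slope $-1$ to the left of $a_1$, and its slope changes to $(-1)^{k-1}$ at $a_k$. Thus $Sf=(\alpha-\lambda)\Psi_R-\lambda K_R$, where
$$\Psi_R(A):=\sum_k(-1)^{k-1}\big(F(a_k)\wedge R\big),\qquad K_R(A):=\#\{k:F(a_k)\vee F(a_k+1)\le R\}.$$
As $\xi=\lambda\bar n/(\alpha-\lambda)$, we obtain
$$\pi(\Psi_R)=\xi\,\pi(K_R)/\bar n. \tag{4.5}$$

The minimum $\ell$ of $F$ is attained at some $a_k$ with $k$ odd. Split the other indices into pairs of consecutive integers. In each pair, let $y$ and $y'$ be the values of $F$ at the odd and the even index, so that $y'\ge y\ge\ell$. By (4.2), $\sum_k(-1)^{k-1}F(a_k)=0$, that is, $\sum(y'-y)=\ell$. Now
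$$\Psi_R=\ell\wedge R-\sum(y'\wedge R-y\wedge R).$$
This lies in $[0,R]$ and equals $R$ if $\ell\ge R$. It vanishes if $\operatorname{diam}A\le R$, since $F(a_k)\le\operatorname{diam}A$ for all $k$. Hence
$$R\,\mathbf 1_{\{\ell\ge R\}}\le\Psi_R\le R\,\mathbf 1_{\{\operatorname{diam}A>R\}},\qquad |A|\,\mathbf 1_{\{\operatorname{diam}A<R\}}\le K_R\le|A|.$$
Inserting these bounds into (4.5) gives the three inequalities in b). $\square$

The proof of Theorem 2.5 needs three lemmas. Fix $\alpha>\frac12$. For odd $B$, let $\mu(B)$ be the $\pi$-probability of the shape of $-B$. The measure $\mu$ is invariant under translations and under the dual dynamics $Y$, and $\sum_{B\ni j}\mu(B)=\bar n$ for each $j$.

Following Swart [Sw13], define for even $A$
$$h(A):=\sum_B\mu(B)\langle\eta_A,B\rangle\le\bar n\,m(A).$$
By (1.4) and the invariance of $\mu$, the process $h(X_t)$ is a nonnegative martingale. A transition changes $\eta_A$ at one site, so the jumps of this martingale are bounded by $\bar n$.

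**Lemma 4.1.** *We have $\rho_t\le Ct^{-1/2}$ for all $t>0$.*

*Proof.* Choose $K\ge1$ with $\pi(|A|\mathbf 1_{\{\operatorname{diam}A>K\}})\le\frac14$. Suppose that $A$ is even, that $j=\max A$, and that $A\cap[j-K,j)=\emptyset$. Then
$$h(A\triangle\{j,j+1\})-h(A)=\sum_{B\ni j}\mu(B)(-1)^{\langle\eta_A,B\rangle}\ge\sum_{B\ni j}\mu(B)\kappa_j(B)-\tfrac12=\tfrac12.$$
The last equality holds because the alternating signs of an odd shape add up to $1$.

Start from $\{0,1\}$, where $h=\bar n$. Given $X_n\ne\emptyset$ with maximum $a$, consider the following event. During $[n,n+1]$, the only rings at the sites $a-1,\dots,a+K+1$ are $\alpha$-rings at $a,\dots,a+K-1$, in this order and before time $n+\frac12$. Its conditional probability is a constant $c>0$. On this event, $X_s$ is of the form just considered for all $s\in[n+\frac12,n+1]$. So the predictable quadratic variation $V$ of $h(X)$ grows by at least $\alpha/8$.

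For $R>\bar n$, let $\tau:=\inf\{t:h(X_t)\ge R\}$. Optional stopping gives $\mathbb P(\tau<\infty)\le\bar n/R$ and $\mathbb EV_\tau\le(R+\bar n)\bar n$. At most one $n$ satisfies $n<\tau\le n+1$, so
$$c\sum_{n\ge0}\mathbb P(\tau>n,\ X_n\ne\emptyset)\le1+\frac8\alpha\,\mathbb EV_\tau\le CR.$$
The summands decrease in $n$. Hence $\rho_n\le\bar n/R+CR/n$, and we take $R$ of order $\sqrt n$. $\square$

For odd $A$ we define a position
$$z(A):=\sum_B\mu(B)\big(\langle\eta_{\{0\}},B\rangle-\langle\eta_A,B\rangle\big).$$
The sum converges absolutely, and $|z(A)-z(A')|\le h(A\triangle A')$. Telescoping over the translates of each shape gives $z(A+1)=z(A)+1$. Therefore
$$|z(A)-a|\le\bar n\operatorname{diam}A\qquad\text{for all }a\in A. \tag{4.6}$$

Apply duality and the invariance of $\mu$ to the $\mu$-integrable function $\langle\eta_{A'},\cdot\rangle-\langle\eta_A,\cdot\rangle$. This gives $P_tz(A)-P_tz(A')=z(A)-z(A')$. So $P_tz-z$ is a constant, which is additive and continuous in $t$.

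Under $\mathbb P_{\{0\}}$, the ratio $\operatorname{diam}(X_t)/t$ tends to $0$ in probability. It is bounded in $L^2$ for $t\ge1$ by Section A.1. By (4.4) and (4.6), the constant is therefore $vt$. Thus $z(X_t)-vt$ is a martingale with jumps bounded by $\bar n$. Its predictable quadratic variation is $\int_0^t\Gamma(X_s)\,ds$, where
$$\Gamma(A):=\sum_jr_j(A)\big(z(A\triangle\{j,j+1\})-z(A)\big)^2\le\bar n^2|A|.$$
We set $\sigma^2:=\pi(\Gamma)\in[\alpha\chi,\bar n^3]$.

**Lemma 4.2.** *Let $a_i^N/N\to x_i$ for $i=1,\dots,k$, and let $X^i$ be the coupled chains started from $\{a_i^N\}$. Then the processes*
$$Z_i^N(t):=\big(z(X^i_{t_N})-vt_N\big)/N$$
*converge jointly in distribution to coalescing Brownian motions started from $x_1,\dots,x_k$.*

*Proof.* We identify the limit through its covariations, as in [NT15]. By the ergodic theorem for the shape and the martingale functional central limit theorem, each $Z_i^N$ converges to a standard Brownian motion. So the vector $Z^N$ is tight. Let $Z$ be a limit point. A limit of martingales with uniformly bounded jumps is a local martingale, and the quadratic covariations converge jointly with the processes [JS03, Secs. VI.6 and IX.1].

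Fix $i\ne j$ and $\varepsilon>0$. The chains $X^i$ and $X^j$ jump simultaneously at rate $|X^i\cap X^j|$. If they intersect while $|Z_i^N-Z_j^N|>\varepsilon$, then by (4.6) one of them has diameter larger than $\varepsilon N/(2\bar n)$. By (1.2), the expected variation of $[Z_i^N,Z_j^N]$ accumulated at such times in $[0,T]$ is at most
$$CT\,\pi\big(|A|\,\mathbf 1_{\{\operatorname{diam}A>\varepsilon N/(2\bar n)\}}\big)\longrightarrow0.$$
Hence $[Z_i,Z_j]$ vanishes until $Z_i$ and $Z_j$ meet.

Now fix $\delta>0$ and a finite set $G$ of times. With probability tending to one, both diameters are at most $\varepsilon N/(4\bar n)$ at all times $s_N$ with $s\in G$. At the first $s\in G$ with $|Z_i^N(s)-Z_j^N(s)|<\varepsilon$, we then have $m(X^i\triangle X^j)\le2\varepsilon N$. By (1.5) and Lemma 4.1, the two chains coincide from rescaled time $s+\delta$ on, except with probability $C\varepsilon/\sqrt\delta$. The portmanteau theorem gives
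$$\mathbb P\big(\exists s\in G,\ \exists t>s+\delta:\ |Z_i(s)-Z_j(s)|<\varepsilon,\ Z_i(t)\ne Z_j(t)\big)\le C\varepsilon/\sqrt\delta,$$
with $C$ independent of $G$. Let $G$ increase to a dense set, then let $\varepsilon\to0$, and then $\delta\to0$. It follows that $Z_i$ and $Z_j$ stay together after meeting.

Lévy's characterization, applied between successive meeting times, now identifies $Z$. $\square$

For $\phi\in C_c^1(\mathbb R)$ and $y\in\mathbb R$, put
$$\Phi_y(\eta):=\frac1N\sum_i\phi\Big(\frac{i-y}N\Big)\bar\eta(i)=\frac1N\sum_B\mu(B)\,\phi\Big(\frac{\max B-y}N\Big)\langle\eta,B\rangle.$$

**Lemma 4.3.** *There are numbers $\varepsilon_N\to0$ such that for all $\eta$, $y$, $\delta\le1$ and $t\le\delta N^2/\sigma^2$,*
$$\mathbb E_\eta\big|\Phi_{y+vt}(\eta_t)-\Phi_y(\eta)\big|\le C\delta^{1/4}+\varepsilon_N.$$

*Proof.* We first treat the mean. By duality and by the invariance of $\mu$, respectively,
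$$\mathbb E_\eta\Phi_{y+vt}(\eta_t)=\frac1N\sum_B\mu(B)\,\mathbb E\Big[\phi\Big(\frac{\max B-vt-y}N\Big)\langle\eta,Y_t^B\rangle\Big],$$
$$\Phi_y(\eta)=\frac1N\sum_B\mu(B)\,\mathbb E\Big[\phi\Big(\frac{\max Y_t^B-y}N\Big)\langle\eta,Y_t^B\rangle\Big].$$
Summing first over translates and then reflecting, we bound the difference by
$$C\,\mathbb E_\pi\Big[1\wedge\frac{|\min X_t-\min X_0-vt|}N\Big]\le\frac{C\sigma\sqrt t}N+C\,\pi\Big(1\wedge\frac{\operatorname{diam}A}N\Big).$$
Here we used (4.6) and the martingale $z(X_t)-vt$. The last term tends to $0$ as $N\to\infty$.

For the variance, let $g_s(\eta):=\mathbb E_\eta\Phi_{y+vt}(\eta_s)$. By duality, changing $\eta(j)$ changes $g_s$ by at most
$$c_j(s):=\frac1N\sum_B\mu(B)\Big|\phi\Big(\frac{\max B-vt-y}N\Big)\Big|\,\mathbb P(j\in Y_s^B).$$
The invariance of $\mu$ and $\pi$ gives $c_j(s)\le\bar n\|\phi\|_\infty/N$ and $\sum_jc_j(s)\le C$. In particular, $g_s$ is in the usual core of the generator of the voter model [Li85, Sec. I.3].

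By (1.5), the expected flip rate of any site at time $s$ is at most $\rho_s$. Computing the quadratic variation of the martingale $g_{t-s}(\eta_s)$ and using Lemma 4.1, we get
$$\operatorname{Var}_\eta\Phi_{y+vt}(\eta_t)\le\int_0^t\rho_s\sum_jc_j(t-s)^2\,ds\le\frac{C\sqrt t}N\le C\sqrt\delta.\qquad\square$$

*Proof of Theorem 2.5.* The upper bound on $\rho_t$ is Lemma 4.1. By Lemma 4.2, the chains started from $\{0\}$ and $\{N\}$ differ at time $N^2/\sigma^2$ with probability bounded away from zero. By (1.5), $N\rho_{N^2/\sigma^2}\ge c$, which gives the lower bound.

We turn to a). We have $\bar u_t^N(\phi)=\Phi_{vt_N}(\eta^N_{t_N})+O(1/N)$. Rounding the shift $vt_N$ to an integer also causes errors of order $1/N$, so we may restart the process in the moving frame. By (1.5), for fixed $t>0$,
$$\sup_x\mathbb E|\bar u_t^N(x)-u_t^N(x)|\le\pi\big(1\wedge(\rho_{t_N}\operatorname{diam}A)\big)\longrightarrow0. \tag{4.7}$$

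*Step 1: sparse initial conditions.* Suppose for the moment that $u_0^N\to u$ and that $\sup_N|\mathbf X_0^N\cap[-R,R]|<\infty$ for every $R$. We claim that $u_t^N\Rightarrow Q_t(u,\cdot)$ for $t>0$.

Passing to a subsequence, we may assume that the sets $\mathbf X_0^N$ accumulate only on a locally finite set $\Sigma$. Then $u$ has a $\{0,1\}$-valued version that is locally constant off $\Sigma$. On each compact set disjoint from $\Sigma$, we have $u_0^N=u$ for large $N$.

Let $b_i:=\lfloor Nx_i+vt_N\rfloor$. By Lemma 4.2, (1.2) and (4.6), the odd sets $N^{-1}Y_{t_N}^{\{b_i\}}$ shrink, jointly in law, to the points $W_i(t)$. These points avoid $\Sigma$ almost surely. So by (1.4),
$$\mathbb E\prod_iu_t^N(x_i)=\mathbb E\prod_i\big\langle\eta_0^N,Y_{t_N}^{\{b_i\}}\big\rangle\longrightarrow\mathbb E\prod_iu(W_i(t)).$$
As $u$ is $\{0,1\}$-valued, this is the moment in (F1). Integrating against test functions proves the claim.

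*Step 2: general initial conditions.* Now assume only that $\bar u_0^N\to u$. Fix $t>0$, and let $\Lambda$ be a limit point of the laws of $u_t^N$. For $0<\delta<t\wedge1$, (1.5) and Lemma 4.1 give
$$\mathbb E|\mathbf X_\delta^N\cap[-R,R]|\le CR/\sqrt\delta,\qquad R\in\mathbb N.$$
Along a further subsequence, these counts and $u_\delta^N$ converge jointly in law. Call the limiting density $U_\delta$. Skorokhod's representation, the Markov property and Step 1 give $\Lambda=\mathbb E\,Q_{t-\delta}(U_\delta,\cdot)$.

By Lemma 4.3 and (4.7), $\mathbb E|U_\delta(\phi)-u(\phi)|\le C\delta^{1/4}$. Letting $\delta\to0$ and using the Feller property, we get $\Lambda=Q_t(u,\cdot)$.

By (4.7), also $\bar u_t^N\Rightarrow Q_t(u,\cdot)$. This holds for every convergent sequence of initial effective densities. The Markov property of $\eta$ therefore gives convergence of all finite-dimensional distributions of $\bar u^N$.

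*Step 3: paths.* Lemma 4.3 is uniform in $\eta$ and $y$. With the strong Markov property, it verifies Aldous' tightness criterion for each process $\bar u^N(\phi)$. Since $\mathcal M_1$ is compact, $\bar u^N$ is tight in the Skorokhod space [Ja86]. So it converges to the continuous process $(u_t)_{t\ge0}$, and we may realize this convergence almost surely and locally uniformly.

Since $\pi$ gives mass $\chi$ to the singleton,
$$\chi u_t^N\le\bar u_t^N,\qquad \chi(1-u_t^N)\le1-\bar u_t^N.$$
Let $s(N)\to t>0$, and let $f$ be a limit point of $u^N_{s(N)}$. Then $\chi f\le u_t$ and $\chi(1-f)\le1-u_t$. By (F2), $u_t$ is $\{0,1\}$-valued, so $f=u_t$. Hence $u^N$ converges locally uniformly on $(0,\infty)$, which proves a).

The set $\mathbf X_t^N$ is exactly the set of jumps of $u_t^N$. So b) follows from a), from (F2), and from the compactness of $\mathcal M_1$, by passing to subsequences. $\square$

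## A Appendix

### A.1 On the construction of the process

Assume (1.1). The rates are nonnegative and bounded, and $r_j(A)=0$ unless $j-1$ or $j$ belongs to $A$. So the minimum of $X_t$ never decreases, and the maximum increases at a bounded rate by at most $2$. Thus
$$X_t\subseteq[\min A,\ \max A+2\Pi_t]$$
for a Poisson process $\Pi$. It follows that the chain does not explode and that $\mathbb E_A\sup_{s\le t}\|X_s\|^k\le C_{k,t}\|A\|^k$. In particular, $L$, $S$ and $P_t$ preserve $\mathcal P$.

Let $f\in\mathcal P$ and $g_s:=SP_sf$. The backward equation and Proposition 3.1 give $\partial_sg_s=SLP_sf=Lg_s$. So $(g_{t-s}(X_s))_{s\le t}$ is a local martingale. It is dominated by a polynomial in $\sup_{s\le t}\|X_s\|$, and hence is a martingale. Taking expectations gives $SP_tf=P_tSf$.

### A.2 Technical lemmas

Here $\theta=0$. Both lemmas adapt the uniqueness method of [BDD91] and [SS08].

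**Lemma A.1.** *If $\chi=0$, then $\frac1T\int_0^T\mathbb P_A(|X_t|=n)\,dt\to0$ for every $A$ and every $n\ge1$.*

*Proof.* We use induction on $n$. Write $E_t:=\{|X_t|=n\}$, and let $\overline{\lim}$ denote the upper limit of time averages. Let $G_K$ be the family of $n$-point sets having two points at distance at most $K$. It is empty if $n=1$.

From any state in $G_K$, the chain has $n-2$ particles one time unit later with probability at least $c(n,K)>0$. Hence $\overline{\lim}\,\mathbb P(X_t\in G_K)=0$. For $n=2$ this holds because $\emptyset$ is a trap, and for $n\ge3$ it follows from the induction hypothesis.

Fix $s>0$, and let $B\notin G_K$ have $n$ points. The odd sets $X_s^{\{b\}}$, $b\in B$, are disjoint with probability tending to one as $K\to\infty$, uniformly in $B$. If they are disjoint and $|X_s^B|=n$, then by (1.3) each is a singleton. Therefore $\overline{\lim}\,\mathbb P(E_t\cap E_{t+s})\le\chi_s$.

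Bonferroni's inequality for $E_{t+s},\dots,E_{t+ks}$ now gives
$$k\,\overline{\lim}\,\mathbb P(E_t)\le1+k^2\sup_{s'\ge s}\chi_{s'}.$$
Let $s\to\infty$ and then $k\to\infty$. $\square$

**Lemma A.2.** *Let $\nu'$ be an invariant law that is translation invariant and gives no mass to the constant configurations. Then $\int(-1)^{\langle\eta,B\rangle}\nu'(d\eta)\to0$ as $|B|\to\infty$, uniformly in $B$.*

*Proof.* Let $\eta_0$, and hence $\eta_1$, have law $\nu'$. Call $i$ *good* if $I(\eta_0)\cap[i-K,i]\ne\emptyset$. Given $\varepsilon>0$, choose $K$ so that a site is good with probability at least $1-\varepsilon$. Choose $B'\subseteq B$ with $|B'|\ge|B|/(K+4)$ such that the windows $[i-K-1,i+2]$, $i\in B'$, are disjoint. With probability at least $1-2\varepsilon$, at least half of the points of $B'$ are good.

For a good $i\in B'$, let $a$ be the largest element of $I(\eta_0)$ not exceeding $i$. Consider two patterns for the clocks in its window during $[0,1]$. In the first, the only rings are $\alpha$-rings at $a,\dots,i-1$, in this order. In the second, these are followed by one $\alpha$-ring at $i$. Each pattern has probability at least $c_K>0$.

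Exchanging the patterns changes $\eta_1$ at $i$ and nowhere else. Indeed, influence travels only to the right and has range two, while the sites $i+1$ and $i+2$ are not updated.

Let $J$ be the set of good $i\in B'$ at which one of the patterns occurs. Condition on $\eta_0$, on $J$, and on all clocks outside the windows of the points of $J$. The choices of pattern are then independent, so
$$\big|\mathbb E(-1)^{\langle\eta_1,B\rangle}\big|\le\mathbb E(1-2c_K)^{|J|}.$$
Given $\eta_0$, the good points belong to $J$ independently, each with probability at least $2c_K$. So the upper limit of the right side as $|B|\to\infty$ is at most $2\varepsilon$. $\square$
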